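# Standard discretizations of the planar Monge–Ampère equation converge without monotonicity or regularization

Claude

*Autonomous unpublished manuscript*

**Abstract.** The centred nine-point scheme for $\det D^2u=f$ is not monotone and has no maximum principle. We prove that on a rectangle it nevertheless converges uniformly to the Alexandrov solution, for every nonnegative $f\in L^1$ and every continuous boundary datum that a convex function can attain. The scheme is uniquely solvable on every grid, and the Poisson iteration of Benamou, Froese and Oberman converges from every starting point. For $f\in BV$ and Lipschitz boundary data the error is $O(h^{1/4}|\log h|)$ in $L^\infty$ and in $H^1_{\rm loc}$. In $H^1_{\rm loc}$ the exponent $1/4$ is sharp. We also prove that the finite element method of Gallistl and Tran converges on convex polygons with no relation between the regularization parameter $\varepsilon$ and the mesh size, and even with $\varepsilon=0$.

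## 1. Introduction and results

Let $\Omega\subset\mathbb R^2$ be a bounded convex polygon, with points $z=(x,y)$, and let $d(z)=\operatorname{dist}(z,\partial\Omega)$. For $f\ge0$ consider
$$\det D^2u=f\ \text{ in }\Omega,\qquad u=g\ \text{ on }\partial\Omega. \tag{1}$$
An *Alexandrov solution* is a convex $u\in C(\overline\Omega)$ with boundary values $g$ whose Monge–Ampère measure $\mu_u(E)=|\partial u(E)|$ has density $f$. There is at most one. It can exist only if $g$ is *admissible*, meaning continuous on $\partial\Omega$ and convex on each side.

### 1.1. Previous results

Convergence to nonsmooth solutions is known for the geometric method of Oliker and Prussner [19], for monotone schemes [5, 15, 18], and for filtered perturbations of monotone schemes [7]. The proofs rely on comparison principles, usually through the framework of Barles and Souganidis [2]. Monotonicity forces wide stencils [13]. The error estimates in [16, 17] assume that $u$ has bounded second derivatives.

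Benamou, Froese and Oberman [3] observed that the plain centred scheme computes singular solutions as well. Awanou [1] calls the convergence of such schemes a long-standing open problem. He obtains local uniqueness and second-order convergence for smooth, strictly convex solutions. For nonsmooth solutions he treats a modified problem, posed on an interior subdomain with regularized data; see also [14, §4.3]. Convergence of the undiscretized Poisson iteration of [3] is proved in [4] under additional hypotheses.

Gallistl and Tran [9] replace (1) by a uniformly elliptic Bellman equation with parameter $\varepsilon>0$. They discretize it with the Lagrange elements of [8], using the Cordes theory of Smears and Süli [22]. Their stability constant is of order $1/\varepsilon$, and they prove convergence in the iterated limit: first $h\to0$, then $\varepsilon\to0$. They leave open how to balance the two parameters, and why small $\varepsilon$ does no harm in computations. Their sequel [11] proves $\varepsilon$-uniform stability and convergence for the *continuous* regularized problem with $f\in L^1$, together with a posteriori bounds.

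### 1.2. The nine-point scheme

Let $\Omega=(0,1)^2$; other rectangles are obtained by scaling the axes. Let $h=1/n\le1/2$ and $\Omega_h=\Omega\cap h\mathbb Z^2$. We identify a function on $\overline\Omega\cap h\mathbb Z^2$ with its piecewise bilinear interpolant. Define the half-step operators
$$D_iv(z)=\frac{v(z+\frac h2e_i)-v(z-\frac h2e_i)}h,\qquad A_iv(z)=\frac{v(z+\frac h2e_i)+v(z-\frac h2e_i)}2 .$$
The usual centred Hessian and five-point Laplacian are
$$Hv=\begin{pmatrix}D_1^2v&A_1A_2D_1D_2v\\ A_1A_2D_1D_2v&D_2^2v\end{pmatrix},\qquad \Delta_hv=\operatorname{tr}Hv .$$
Given $F\ge0$ on $\Omega_h$ and values at the boundary nodes, the scheme of [3] is
$$\det Hv=F,\qquad \Delta_hv\ge0\qquad\text{in }\Omega_h. \tag{2}$$
Every solution has $Hv\ge0$.

The scheme has no maximum principle. For $h=1/2$, take the value $0$ at the centre, $1$ at the midpoints of the sides, $6$ at $(0,0)$ and $(1,1)$, and $2$ at the other corners. This solves (2) with $F=0$ and has a strict interior minimum.

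**Theorem 1 (solvability and stability).**

(a) *For all $F\ge0$ and all boundary values, (2) has exactly one solution. The iteration*
$$\Delta_hv^{j+1}=(|Hv^j|^2+2F)^{1/2},$$
*with these boundary values and the Frobenius norm $|\cdot|$, converges to it from every starting point. It is a contraction with factor $(1-h^2/2)^{1/2}$ in the norm $\|\Delta_h\cdot\|_{\ell^2(\Omega_h)}$.*

(b) *Let $v,\tilde v$ solve (2) with right-hand sides $F,\tilde F$ and arbitrary boundary values. Put*
$$\eta^2=\|v-\tilde v\|_{H^1(\partial\Omega)}^2+h^2\sum_{\Omega_h}d\,\big(\sqrt F-\sqrt{\tilde F}\big)^2 .$$
*Then $\|v-\tilde v\|_{L^\infty(\Omega)}\le C\eta$, and $\|v-\tilde v\|_{H^1(K)}\le C_K\eta$ for $K\Subset\Omega$. Here $C$ is absolute and $C_K$ depends only on $K$.*

Let $u_h$ solve (2) with $F=f_h\ge0$ and $u_h=g$ at the boundary nodes. We regard $f_h$ as constant on each square of side $h$ centred at a node. Put $\ell(t)=\min(t,1-t)$.

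**Theorem 2 (convergence).** *Let $g$ be admissible. Assume that $f_h\to f$ in $L^1_{\rm loc}(\Omega)$ and that*
$$\sup_h\ h^2\sum_{\Omega_h}\big(\ell(x)+\ell(y)\big)f_h<\infty. \tag{3}$$
*Then (1) has an Alexandrov solution $u$, and $u_h\to u$ uniformly on $\overline\Omega$.*

The hypotheses hold for every nonnegative $f\in L^1(\Omega)$ if $f_h$ is the *cell average* of $f$, that is, its average over these squares. They also hold, with point values of $f$, for the standard test case $u=-\sqrt{2-|z|^2}$, where $f\notin L^1$.

**Theorem 3 (rate).** *Let $g$ be admissible and Lipschitz, let $0\le f\in BV(\Omega)$, and let $f_h$ be the cell average of $f$. Then for every $K\Subset\Omega$,*
$$\|u-u_h\|_{L^\infty(\Omega)}+\|u-u_h\|_{H^1(K)}\le C(f,g,K)\,h^{1/4}|\log h| .$$
*The logarithm can be omitted if $u$ is Lipschitz. For $u=|x-y|$ and $K=(\frac18,\frac78)^2$ there is $c>0$ with $\|u-u_h\|_{H^1(K)}\ge ch^{1/4}$ for all small $h$.*

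### 1.3. The finite element method of Gallistl and Tran

Let $\Omega$ be any convex polygon, and let $0\le f\in L^1(\Omega)$. Let $g\in H^2(\Omega)$ have admissible trace. Let $W\subset H^1(\Omega;\mathbb R^2)$ consist of the fields with zero tangential trace. On shape-regular triangulations of maximal diameter $h$, let $W_h\subset W$ and $X_h\subset H^1_0(\Omega)$ be the Lagrange spaces of a fixed degree $k\ge1$. For $0\le\varepsilon\le\frac12$ put
$$R_\varepsilon(M,\xi)=\min\Big\{|A|^{-2}\big(A:M-2\xi\sqrt{\det A}\big)\ :\ A=A^T\ge\varepsilon I,\ \operatorname{tr}A=1\Big\}.$$
The method seeks $w_h\in W_h$ and $u_h\in g+X_h$ such that
$$\int_\Omega R_\varepsilon(Dw_h+D^2g,\sqrt f)\operatorname{div}\psi+\sigma\operatorname{rot}w_h\operatorname{rot}\psi=0\qquad(\psi\in W_h), \tag{4}$$
$$\int_\Omega\big(\nabla(u_h-g)-w_h\big)\cdot\nabla\chi=0\qquad(\chi\in X_h). \tag{5}$$
We allow any $\sigma\in[\frac12,1]$. This includes the $\varepsilon$-dependent choice in [9].

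**Theorem 4 (no regularization is needed).**

(a) *For every mesh and every $\varepsilon\in[0,\frac12]$, problem (4)–(5) has exactly one solution. If $\tilde u_h$ corresponds to $\tilde f$ and the same $g$, then*
$$\|u_h-\tilde u_h\|_{H^1(\Omega)}\le C\big\|\sqrt f-\sqrt{\tilde f}\big\|_{L^2(\Omega)},$$
*where $C$ depends only on $\Omega$, $k$ and the shape regularity.*

(b) *Problem (1) has an Alexandrov solution $u\in H^1(\Omega)$. Along every sequence $(\varepsilon,h)\to(0,0)$, with $\varepsilon=0$ allowed, $u_h\rightharpoonup u$ in $H^1(\Omega)$ and $w_h+\nabla g\to\nabla u$ in $L^2_{\rm loc}(\Omega)$. If the meshes are quasi-uniform, then $u_h\to u$ uniformly on $\overline\Omega$.*

To my knowledge Theorems 1–4 are new. They are two-dimensional results. I do not claim that the $L^\infty$ exponent in Theorem 3 is sharp, and Theorem 4 gives no rate.

### 1.4. Method

The proofs replace monotonicity by the divergence structure of the determinant. In the nine-point scheme, $\det Hv$ is an exact discrete double divergence plus a nonnegative variance. In the finite element method, a concave weight in the Miranda–Talenti identity gives coercivity that survives at $\varepsilon=0$.

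Several ingredients are classical. Integrating the Hessian determinant by parts goes back to Bernstein, and (6) below is the very weak Hessian [10]. Lemma 5 is a form of Minty's trick. Mollifying a solution to obtain a subsolution is Krylov's device [12]. Lemma 9 is the superapproximation argument of Nitsche and Schatz.

## 2. Identifying a limit

We use these facts about convex functions [6, Ch. 2].

* **(F1)** $\mu_v$ is weakly continuous under locally uniform convergence of $v$, and $\mu_{v+w}\ge\mu_v+\mu_w$.
* **(F2)** If $O$ is bounded and open, $v,w\in C(\overline O)$, $\mu_v\le\mu_w$ in $O$ and $v\ge w$ on $\partial O$, then $v\ge w$ in $O$.
* **(F3)** If $v\in C(\overline\Omega)$ vanishes on $\partial\Omega$, then $v^2\le C\,d\,\mu_v(\Omega)$.

By Alexandrov's theorem, a convex $v$ has a second-order expansion at almost every point. Its Hessian $M\ge0$ is the density of the absolutely continuous part of the measure $D^2v$. Applying (F1) to the quadratic blow-ups shows that $\det M$ is the density of the absolutely continuous part of $\mu_v$.

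For $v\in H^1_{\rm loc}$ define the distribution
$$\operatorname{Det}v=(v_xv_y)_{xy}-\tfrac12(v_y^2)_{xx}-\tfrac12(v_x^2)_{yy}. \tag{6}$$
It equals $\det D^2v$ for smooth $v$ and is continuous under strong $H^1_{\rm loc}$ convergence. For symmetric $Q$ write $q(z)=\frac12z\cdot Qz$. If $v$ is convex, mollification and (F1) give
$$\operatorname{Det}(v-q)=\mu_v-\operatorname{cof}Q:D^2v+\det Q .$$

**Lemma 5.** *Let $v$ be convex and $0\le f\in L^1_{\rm loc}$. If $\operatorname{Det}(v-q)\le4(\sqrt f-\sqrt{\det Q})^2$ for every $Q>0$, then $\mu_v=f$.*

*Proof.* Letting $Q\to0$ gives $\mu_v\le4f$. So $\mu_v$ is absolutely continuous, with density $\det M$. Take densities in the hypothesis for a countable dense set of matrices $Q$. By continuity, at almost every point
$$\det(M-Q)\le4\big(\sqrt f-\sqrt{\det Q}\big)^2\quad\text{for all }Q\ge0 .$$
If $\det M>f$, choose $Q=\theta M$ with $0\le\theta<1$ and $\det Q=f$. If $\det M<f$, choose $Q=M+tI$ with $t>0$ and $\det Q=f$. In both cases the left side is positive and the right side is zero. Hence $\det M=f$. ∎

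## 3. Proof of Theorem 1

For $M,M'\ge0$ the arithmetic–geometric mean inequality gives $\operatorname{cof}M':M\ge2\sqrt{\det M\det M'}$. Hence
$$\det(M-M')\le\big(\sqrt{\det M}-\sqrt{\det M'}\big)^2. \tag{7}$$

### 3.1. A discrete null Lagrangian

At interior nodes define
$$Nv=D_1^2v\,D_2^2v-A_1A_2\big[(D_1D_2v)^2\big],\qquad Vv=A_1A_2\big[(D_1D_2v)^2\big]-(A_1A_2D_1D_2v)^2 .$$
Thus $Vv$ is the variance of the mixed differences on the four adjacent grid squares, and
$$\det Hv=Nv+Vv,\qquad Vv\ge0. \tag{8}$$

**Lemma 6.** *Every grid function satisfies*
$$2Nv=2D_1D_2\big(A_2D_1v\cdot A_1D_2v\big)-D_1^2A_2\big[(D_2v)^2\big]-D_2^2A_1\big[(D_1v)^2\big]. \tag{9}$$
*For grid values $0\le s<t\le1$, let $E(x)=h\sum_{s<y<t}(D_2v(x,y))^2$, summed over midpoints of vertical edges. Then for grid values $0<x<1$,*
$$\tfrac12D_1^2E(x)\ge-h\sum_{s<y<t}Nv(x,y)+D_2v(x,t-\tfrac h2)\,D_1^2v(x,t)-D_2v(x,s+\tfrac h2)\,D_1^2v(x,s), \tag{10}$$
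*where the sum is over nodes.*

*Proof.* Both sides of (9) are quadratic forms in $v$. It suffices to compare their polarizations on products $a(x)b(y)$ and $\tilde a(x)\tilde b(y)$. Put
$$\alpha=\tilde aD_1^2a,\qquad\tilde\alpha=aD_1^2\tilde a,\qquad\Gamma=A_1(D_1a\,D_1\tilde a),$$
and define $\beta,\tilde\beta,\Gamma'$ likewise from $b,\tilde b$. The discrete product rules are
$$D_1(A_1\tilde a\,D_1a)=\alpha+\Gamma,\qquad D_1^2(a\tilde a)=\alpha+\tilde\alpha+2\Gamma .$$
The left side of (9) polarizes to $\alpha\tilde\beta+\tilde\alpha\beta-2\Gamma\Gamma'$. The right side polarizes to
$$(\alpha+\Gamma)(\tilde\beta+\Gamma')+(\tilde\alpha+\Gamma)(\beta+\Gamma')-(\alpha+\tilde\alpha+2\Gamma)\Gamma'-\Gamma(\beta+\tilde\beta+2\Gamma').$$
These are equal.

For (10), the second product rule gives
$$\tfrac12D_1^2\big[(D_2v)^2\big]=D_2v\,D_2D_1^2v+A_1\big[(D_1D_2v)^2\big].$$
Sum over the midpoints between $s$ and $t$, and sum the first term by parts. The sum of the nonnegative second term over midpoints is at least the sum of its $A_2$-average over the nodes strictly between $s$ and $t$. ∎

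We will invert $D_1^2$ with the Green function $G(x_0,x)=\min(x_0,x)-x_0x$. It satisfies $0\le G(x_0,x)\le\ell(x)$, and for every grid function $E$ on $[0,1]$,
$$E(x_0)+h\sum_{0<x<1}G(x_0,x)D_1^2E(x)=(1-x_0)E(0)+x_0E(1). \tag{11}$$

### 3.2. Solvability

Since $(\operatorname{tr}M)^2-|M|^2=2\det M$, the fixed points of the iteration are exactly the solutions of (2). The map $M\mapsto(|M|^2+2F)^{1/2}$ is $1$-Lipschitz. By Banach's fixed point theorem it therefore suffices to show
$$\sum_{\Omega_h}|He|^2\le(1-h^2/2)\sum_{\Omega_h}(\Delta_he)^2\qquad\text{if }e=0\text{ on }\partial\Omega .$$

Extend $e$ by odd reflections to a $2$-periodic function. Then $\Delta_he=0$ on the reflection lines, so it suffices to prove the inequality on the period cell. Only the modes $e^{i\pi(jx+ly)}$ with $1\le|j|,|l|\le n-1$ occur. Put $a=\sin^2(j\pi h/2)$ and $b=\sin^2(l\pi h/2)$; both lie in $[h^2,1]$.

Up to the factor $16/h^4$, the squared symbol of $\Delta_h$ is $(a+b)^2$. The squared norm of the symbol of $H$ is
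$$a^2+b^2+2ab(1-a)(1-b)\le(a+b)^2-2ab\max(a,b)\le\big(1-\tfrac12\min(a,b)\big)(a+b)^2 .$$
Parseval's identity proves (a).

### 3.3. Stability

We prove (b) together with the estimate
$$h^2\sum_{K\cap\Omega_h}V(v-\tilde v)\le C_K\eta^2. \tag{12}$$

Use (a) to define an intermediate solution $\hat v$. Its right-hand side is $\tilde F$ where $\ell(x)\le\ell(y)$, and $F$ elsewhere. Its boundary values are chosen so that $\hat v=\tilde v$ on the vertical sides and $v-\hat v$ is affine on each horizontal side. By (7), the difference $e=v-\hat v$ satisfies
$$\|e\|_{H^1(\partial\Omega)}\le C\eta,\qquad h^2\sum_{\Omega_h}\ell(x)(\det He)_+\le\eta^2 .$$
The other difference $\hat v-\tilde v$ is affine on the vertical sides and satisfies the same bounds with $x$ and $y$ exchanged. Since $V$ is a nonnegative quadratic form, it suffices to prove the three estimates for $e$.

Apply (10) to $e$ with $s=0$ and $t=1$. The boundary terms vanish. By (8) and (11),
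$$E(x_0)+2h^2\sum_{\Omega_h}G(x_0,x)\,Ve\le C\eta^2\qquad\text{for every }x_0 .$$
This bounds $\|e\|_{L^\infty}$ and $\|e_y\|_{L^2(\Omega)}$ by $C\eta$. Taking $x_0$ nearest to $1/2$ gives (12) for $e$.

It remains to bound $e_x$. Fix $0\le\zeta\in C_c^\infty(0,1)$. Put $\phi=\zeta(x)^2y(1-y)$ and $X=h^2\sum A_1(\zeta^2)(D_1e)^2$, summed over all horizontal edges. Multiply (9) by $h^2\phi$, sum over $\Omega_h$, and sum by parts. With constants depending on $\zeta$:

* The left side is at most $C\eta^2$, since $\phi\le C\ell(x)$.
* The first term on the right is $O(\eta\sqrt X)$, since $|D_1D_2\phi|\le CA_1\zeta$.
* The second term is $O(\eta^2)$, by the bound on $E$.
* The third term, with its sign, is $2X+O(\eta^2)$. Indeed $D_2^2\phi=-2\zeta^2$, and $|D_1e|\le C\eta$ on the horizontal sides.

Hence $X\le C\eta^2$, which completes the proof. ∎

## 4. Proof of Theorem 2

**Step 1: equicontinuity up to the boundary.** Normalize $\max g=0$, and let $h\le1/4$. The function $u_h$ is convex along every horizontal and vertical grid line, including the sides. In particular $u_h\le0$. For a grid value $s\in[0,\frac14]$ put
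$$E_s(x)=h\sum_{s<y<1-s}(D_2u_h)^2,\qquad B(s)=\max\big\{-u_h(x,y):0\le x\le1,\ y\in\{s,1-s\}\big\}.$$
Convexity in $y$ gives
$$D_2u_h(x,s+\tfrac h2)\le\tfrac43B(s),\qquad D_2u_h(x,1-s-\tfrac h2)\ge-\tfrac43B(s).$$
On the two rows $y\in\{s,1-s\}$ we have $D_1^2u_h\ge0$, and (11) gives $h\sum_xG(x_0,x)D_1^2u_h(x,y)\le B(s)$. Now use (10) with $Nu_h\le f_h$, followed by (11) and (3). This yields
$$E_s(x)\le E_s(0)+E_s(1)+C+6B(s)^2. \tag{13}$$

Let $b(t)$ be $1$ plus the larger of the Lipschitz constants of $g(0,\cdot)$ and $g(1,\cdot)$ on $[t,1-t]$. A continuous convex function on $[0,1]$ has a monotone, integrable derivative. So $b$ is nonincreasing and integrable on $(0,\frac12)$. Put
$$\kappa(s)=\Big(s\int_s^{1/2}b^2\Big)^{1/2}.$$
For $2^{-i}\le s\le2^{1-i}$ we have $\kappa(s)\le C\sum_{j=2}^i2^{(j-i)/2}\,2^{-j}b(2^{-j})$. Since $\sum_j2^{-j}b(2^{-j})<\infty$, it follows that
$$\int_0^{1/4}\kappa(s)\frac{ds}s<\infty .$$
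Directly from the definition, $\kappa(s)\le C\int_{s/2}^s\kappa(t)\,dt/t$.

Let $\tau(s,t)$ be the maximum over grid values $x$ of the total variation of $u_h(x,\cdot)$ on $[s,t]\cup[1-t,1-s]$. For $h\le s\le\frac14$, Jensen's inequality gives $E_s(0)+E_s(1)+1\le C\kappa(s)^2/s$. By (13) and Cauchy–Schwarz,
$$\tau(s,2s)\le C\kappa(s)+C\sqrt s\,B(s). \tag{14}$$
Similarly, (13) with $s=0$ and the continuity of $g$ give $\tau(0,h)\le C\kappa(h)+o(1)\to0$.

Apply (14) for $s=h,2h,4h,\dots\le\frac14$, using $B(2s)\le B(s)+\tau(s,2s)$ and $B(h)\le C$. The sums of $\kappa(s)$ and of $\sqrt s$ over these values are bounded independently of $h$. The discrete Gronwall inequality therefore gives $B(s)\le C$ for all of them. Summing (14) now yields
$$\limsup_{h\to0}\tau(0,t)\le C\int_0^t\kappa(s)\frac{ds}s,$$
and the right side tends to $0$ with $t$.

For fixed $t$ and $h\le t$, choose $s=2^jh\in(t/2,t]$ in (13). This bounds $u_h(x,\cdot)$ in $C^{0,1/2}[t,1-t]$, uniformly in $x$ and $h$. The same arguments apply with $x$ and $y$ exchanged. Thus $(u_h)$ is bounded and equicontinuous on $\overline\Omega$.

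**Step 2: the limit.** Let a subsequence converge uniformly to $v$. Then $v=g$ on $\partial\Omega$. Testing $Hu_h\ge0$ with nonnegative smooth functions shows that $v$ is convex.

By convexity along grid lines, $D_iu_h$ lies between the backward and forward difference quotients of $u_h$ with any fixed small step, once $h$ is small. Hence $D_iu_h$ is locally bounded. It also follows that $D_iu_h(z_h)\to\partial_iv(z)$ whenever $z_h\to z$ and $v$ is differentiable at $z$.

Let $Q>0$. By (7) and (8),
$$N(u_h-q)\le\det(Hu_h-Q)\le\big(\sqrt{f_h}-\sqrt{\det Q}\big)^2 .$$
Multiply by $h^2\phi$ with $0\le\phi\in C_c^\infty(\Omega)$ and sum. Use (9) to move the outer differences onto $\phi$. By dominated convergence the left side tends to $\langle\operatorname{Det}(v-q),\phi\rangle$. The right side tends to $\int\phi(\sqrt f-\sqrt{\det Q})^2$. Lemma 5 gives $\mu_v=f$.

So $v$ solves (1). By uniqueness the whole sequence converges. ∎

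## 5. Proof of Theorem 3

Extend $f$ by zero and let $\mathrm{TV}(f)$ be its total variation on $\mathbb R^2$. Put $\delta=\sqrt h$.

### 5.1. Lipschitz solutions

Suppose $u$ is $L$-Lipschitz and $\mathrm{TV}(f)\le L^2$. We show that
$$\|u-u_h\|_{L^\infty(\Omega)}^2+\|u-u_h\|_{H^1(K)}^2+h^2\sum_{K\cap\Omega_h}Vu_h\le C_KL^2\delta. \tag{15}$$
Extend $u$ to a convex $L$-Lipschitz function on $\mathbb R^2$. Let $\omega_\delta\ge0$ be a standard mollifier supported in $B_\delta(0)$. Put $u^\delta=u*\omega_\delta$ and $J=\det D^2u^\delta$.

*The continuous residual.* For smooth $v,w$ and $\phi\in C_c^\infty(\mathbb R^2)$, integration by parts gives
$$\int\phi\,(\det D^2w-\det D^2v)=\frac12\int(w-v)\operatorname{cof}D^2(v+w):D^2\phi .$$
Suppose that $v,w$ are convex and $L$-Lipschitz, and that $\phi=\phi_1-\phi_2$ with $\phi_i$ smooth, convex and $1$-Lipschitz. Then
$$0\le\operatorname{cof}D^2(v+w):D^2\phi_i\le L\det D^2\big((v+w)/L+\phi_i\big).$$
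The last expression has integral at most $9\pi L$, because the gradient takes values in a disc of radius $3$. So the left side of the identity is at most $9\pi L\|w-v\|_\infty$.

The function $d$, extended by zero, equals $\max(\frac12,\phi_2)-\phi_2$ with $\phi_2=\max(|x-\frac12|,|y-\frac12|)$. By mollification and (F1) we may therefore take $\phi=d$, $v=u$ and $w=u^\delta$. This gives
$$\int_\Omega d\,(J-f)\le CL^2\delta .$$

Put $\xi=\sqrt f$. For $Q>0$ with $\det Q=1$ we have $Q:D^2u\ge2\xi$ as measures. Mollifying and minimizing over $Q$ gives $\sqrt J\ge\xi*\omega_\delta$. Also $\xi(z)(\xi(z)-\xi(z'))\le|f(z)-f(z')|$, so $\int\xi\,(\xi-\xi*\omega_\delta)_+\le\delta\,\mathrm{TV}(f)$. Consequently
$$\int_\Omega d\,(\sqrt J-\sqrt f)^2=\int_\Omega d\,(J-f)+2\int_\Omega d\,\xi(\xi-\sqrt J)\le CL^2\delta. \tag{16}$$

*The discrete residual.* Put $m(z)=\delta^{-2}\Delta u(B_{2\delta}(z))$. Convexity and the Lipschitz bound give
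$$m\le CL/\delta,\qquad h^2\sum_{\Omega_h}m\le CL,\qquad |D^ju^\delta|\le C\delta^{2-j}m(z)\ \text{ on }B_\delta(z)\quad(j=2,3,4).$$
By Taylor's formula, $|Hu^\delta-D^2u^\delta|\le Ch^2\delta^{-2}m\le\lambda$ at the nodes, with $\lambda=CL\delta$.

Let $U$ be the grid function with nodal values $u^\delta+\lambda|z|^2$. Then
$$0\le D^2u^\delta\le HU\le D^2u^\delta+3\lambda I,\qquad|\det HU-J|\le C(\lambda m+\lambda^2).$$
Let $J_h$ be the cell average of $J$. At the nodes, Taylor's formula gives
$$|J-J_h|+VU\le Ch^2\delta^{-2}m^2\le CL\delta m .$$
Therefore
$$h^2\sum_{\Omega_h}\big(|\det HU-J_h|+VU\big)\le CL^2\delta. \tag{17}$$

Let $S$ be the square of side $h$ centred at $z\in\Omega_h$. The triangle inequality in $L^2(S)$ gives $h^2(\sqrt{J_h}-\sqrt{f_h})^2\le\int_S(\sqrt J-\sqrt f)^2$, and $d(z)\le2d$ on $S$. Combining this with (16) and (17),
$$h^2\sum_{\Omega_h}d\,\big(\sqrt{\det HU}-\sqrt{f_h}\big)^2\le CL^2\delta .$$

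*Conclusion.* Two convex $L$-Lipschitz functions $a,b$ on $[0,1]$ satisfy $\int|a'-b'|^2\le8L\|a-b\|_\infty$, by integration by parts. The interpolant $U$ is convex and $CL$-Lipschitz on each horizontal and vertical line, and $\|U-u\|_{L^\infty(\Omega)}\le CL\delta$. Hence
$$\|U-u\|_{H^1(\Omega)}^2+\|U-u_h\|_{H^1(\partial\Omega)}^2\le CL^2\delta .$$
So the pair $u_h,U$ has $\eta^2\le CL^2\delta$. Theorem 1(b), (12) and (17) prove (15).

### 5.2. General data

Choose $t=2^{-i}\in(h/2,h]$ and put $\tilde f=f\mathbf 1_{\{d>t\}}$. Let $\tilde u$ solve (1) with data $\tilde f,g$; it exists by Theorem 2. Slicing along horizontal and vertical lines gives
$$\mathrm{TV}(\tilde f)\le C\,\mathrm{TV}(f),\qquad\int_{\{d\le s\}}f\le Cs\,\mathrm{TV}(f).$$

We claim that $\tilde u$ is $C|\log h|$-Lipschitz. For $1\le j<i$ let $w_j$ solve (1) with zero boundary values and right-hand side $f\mathbf 1_{\{2^{-j-1}<d\le2^{-j}\}}$. By (F3), $w_j^2\le C2^{-j}d$. Thus $w_j\ge-Cd$ where $d\ge2^{-j-1}$. In the remaining boundary strip $\mu_{w_j}=0$ and $-Cd$ is convex, so (F2) gives the same bound there.

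With $L_g$ the Lipschitz constant of $g$, the function
$$\bar g=\max\{g(x,0)-L_gy,\ g(x,1)-L_g(1-y),\ g(0,y)-L_gx,\ g(1,y)-L_g(1-x)\}$$
is a convex Lipschitz extension of $g$. By (F1) and (F2),
$$\tilde u\ge\bar g+\sum_jw_j\ge\bar g-C|\log h|\,d .$$
Let $0\ne p\in\partial\tilde u(z)$, and follow the ray from $z$ in direction $p$ to $z'\in\partial\Omega$. Then
$$|p|\,|z'-z|\le\bar g(z')-\tilde u(z)\le C|\log h|\,|z'-z| .$$
This proves the claim. So (15) applies to $\tilde u$ and its approximation $\tilde u_h$, with $L=C|\log h|$.

On *every* grid, the discrete solutions for $f$ and $\tilde f$ have $\eta^2\le\int(f-\tilde f)\le Ct$. By Theorem 1(b), they differ by $O(\sqrt t)$ in $L^\infty(\Omega)$ and in $H^1(K)$. Refine that grid with $t$ fixed. Theorem 2 and weak lower semicontinuity give the same bound for $u-\tilde u$. The triangle inequality proves the upper bound in Theorem 3.

### 5.3. Sharpness

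Let $u=|x-y|$, so that $f=0$. Put $T=A_2D_2D_1^2$. Jensen's inequality for $A_2$ and the identity $A_1(a^2)=(A_1a)^2+\frac{h^2}4(D_1a)^2$ give $Vv\ge\frac{h^2}4(Tv)^2$. By (15),
$$h^2\sum_{K\cap\Omega_h}(Tu_h)^2\le C\delta^{-3}.$$

Choose a nonzero $\zeta\ge0$ in $C_c^\infty(\frac12,\frac32)$, and $\chi\in C_c^\infty(-1,1)$ with $\chi(s)=s$ near $0$. Put
$$r=\theta\delta,\qquad\phi=\zeta(x+y)\,\chi\big((x-y)/r\big),$$
where $\theta\in(0,1)$ is fixed below and $h$ is small depending on $\theta$.

The difference $D_1^2u$ equals $2/h$ at diagonal nodes and vanishes at all other nodes. Moreover $A_2D_2\phi(x,x)=-(\zeta(2x+h)+\zeta(2x-h))/(2r)$. Summation by parts and Cauchy–Schwarz give
$$h^2\sum\phi\,Tu\ge\frac cr,\qquad\Big|h^2\sum\phi\,Tu_h\Big|\le Cr^{1/2}\delta^{-3/2}=\frac{C\theta^{3/2}}r,$$
with $c,C$ independent of $\theta$. Fix $\theta$ with $C\theta^{3/2}\le c/2$. Let $I_hu$ be the bilinear interpolant of $u$. Then
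$$\frac c{2r}\le h^2\sum(A_2D_2D_1\phi)\,D_1(u-u_h)\le Cr^{-3/2}\|\nabla(I_hu-u_h)\|_{L^2(K)} .$$
So the last norm is at least $c'h^{1/4}$. Since $\|\nabla(u-I_hu)\|_{L^2(\Omega)}\le Ch^{1/2}$, the lower bound follows. ∎

## 6. Proof of Theorem 4

In this section $\|\cdot\|$ is the $L^2(\Omega)$ norm and $I_h$ is nodal interpolation. We write $\operatorname{rot}w=\partial_xw_2-\partial_yw_1$ and $w^\perp=(-w_2,w_1)$. Constants are independent of $\varepsilon$, $\sigma$ and $h$. We use the standard fact that $\Delta:H^2\cap H^1_0\to L^2$ is an isomorphism on a convex polygon.

### 6.1. Three lemmas

**Lemma 7.** *Let $M,M'\in\mathbb R^{2\times2}$ and $\xi,\xi'\ge0$. Put $P=M-M'$, $\rho=P_{21}-P_{12}$ and $r=R_\varepsilon(M,\xi)-R_\varepsilon(M',\xi')$. Then*
$$\det P+\tfrac12r^2+\tfrac14\rho^2+\tfrac\varepsilon4|\operatorname{sym}P|^2\le r\operatorname{tr}P+\sigma\rho^2+4(\xi-\xi')^2 .$$

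*Proof.* For $A$ as in the definition of $R_\varepsilon$, put $\gamma=|A|^{-2}=(1-2\det A)^{-1}\in[1+\varepsilon,2]$. Then
$$|I-\gamma A|^2+\tfrac18\big(2\gamma\sqrt{\det A}\big)^2=2-\gamma+\tfrac14\gamma(\gamma-1)\le1-\tfrac\varepsilon2 .$$
The function $\operatorname{tr}M-R_\varepsilon(M,\xi)$ is the maximum over $A$ of the linear functions $(I-\gamma A):M+2\gamma\sqrt{\det A}\,\xi$. By Cauchy–Schwarz,
$$(\operatorname{tr}P-r)^2\le(1-\tfrac\varepsilon2)|\operatorname{sym}P|^2+8(\xi-\xi')^2 .$$
Expand the square. Then use $(\operatorname{tr}P)^2-|\operatorname{sym}P|^2=2\det P-\frac12\rho^2$ and $\sigma\ge\frac12$. ∎

**Lemma 8.** *Smooth fields are dense in $W$. For $w\in W$ and $\phi\in C^2(\overline\Omega)$,*
$$\int\phi\det Dw=-\frac12\int w^\perp\cdot D^2\phi\,w^\perp+\int(\operatorname{rot}w)\,w^\perp\cdot\nabla\phi. \tag{18}$$
*This also holds for every $w\in H^1$ if $\phi$ has compact support in $\Omega$. For $w\in W$ we have $\|Dw\|^2=\|\operatorname{div}w\|^2+\|\operatorname{rot}w\|^2$ and*
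$$\int\operatorname{cof}D^2g:Dw\ge-\|D^2g\|\big(\|(\operatorname{div}w)_-\|+\|\operatorname{rot}w\|\big). \tag{19}$$

*Proof.* Truncate the length of $w$, multiply by logarithmic cutoffs at the corners, and use a partition of unity. This approximates $w$ in $H^1$ by finite sums of fields in $W$, each supported either inside $\Omega$ or near a compact part of one open side. Each of these fields is a nonnegative scalar multiple of $w$. Near one side, the boundary condition concerns a single Cartesian component. Density of smooth fields follows.

For smooth $w$ put $Y=w\operatorname{div}w-(w\cdot\nabla)w$. Direct calculation gives
$$2\det Dw=\operatorname{div}Y,\qquad Y=-\operatorname{div}(w^\perp\otimes w^\perp)-2(\operatorname{rot}w)\,w^\perp .$$
If $w\in W$, then $Y\cdot\nu=0$ and $w^\perp\cdot\nu=0$ on each side, where $\nu$ is the outer normal. Two integrations by parts and density give (18). The norm identity is the case $\phi=1$, since $(\operatorname{div}w)^2+(\operatorname{rot}w)^2-|Dw|^2=2\det Dw$.

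Next we show that the left side of (19) is nonnegative if $w\in W$ and $w\cdot\nu\ge0$. It vanishes for fields supported inside $\Omega$. By the first paragraph we may thus assume that $w$ is supported near one side, say $\{y=0\}$, with $\Omega\subset\{y>0\}$. Mollifying $g$ in $x$ preserves its convexity along that side. For the mollified function, integration by parts gives
$$\int_\Omega\operatorname{cof}D^2g:Dw=\int_{\{y=0\}}g_{xx}\,w\cdot\nu\ge0,$$
and we pass to the limit.

For general $w\in W$, let $v\in H^2\cap H_0^1$ solve $\Delta v=(\operatorname{div}w)_+$. Then $\nabla v\in W$. Also $v\le0$, so $\partial_\nu v\ge0$ and the preceding paragraph applies to $\nabla v$. Since $\|D(w-\nabla v)\|^2=\|(\operatorname{div}w)_-\|^2+\|\operatorname{rot}w\|^2$, we obtain (19). ∎

Given $r,\rho\in L^2(\Omega)$, write
$$B_\phi(\psi)=\int\phi\,(r\operatorname{div}\psi+\sigma\rho\operatorname{rot}\psi).$$

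**Lemma 9.** *Suppose that $B_1$ vanishes on $W_h$, and that $|D^j\phi|\le\Lambda h^{1-j}$ for $1\le j\le k+1$. Let $O$ be the union of the elements meeting $\operatorname{supp}\phi$. Then*
$$|B_\phi(\psi)|\le C\Lambda(\|r\|+\|\rho\|)\|\psi\|_{L^2(O)}\qquad(\psi\in W_h).$$

*Proof.* By the product rule, $B_\phi(\psi)-B_1(\phi\psi)$ satisfies this bound. Since $I_h(\phi\psi)\in W_h$, we have $B_1(\phi\psi)=B_1(\phi\psi-I_h(\phi\psi))$. On an element $T$ of diameter $h_T$ we have $D^{k+1}\psi=0$. The interpolation and inverse estimates give
$$\|D(\phi\psi-I_h(\phi\psi))\|_{L^2(T)}\le Ch_T^k\sum_{j=1}^{k+1}\Lambda h^{1-j}\|D^{k+1-j}\psi\|_{L^2(T)}\le C\Lambda\|\psi\|_{L^2(T)} .\qquad∎$$

### 6.2. Stability, a priori bounds and existence

*Stability and uniqueness.* Let $w_h,\tilde w_h$ solve (4) for $f,\tilde f$. Put $e=w_h-\tilde w_h$ and $\rho=\operatorname{rot}e$, and let $r$ be the difference of the two values of $R_\varepsilon$. Then $B_1=0$ on $W_h$. Let $\eta=\|\sqrt f-\sqrt{\tilde f}\|$.

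Integrating Lemma 7 and using $\int\det De=0$ gives $\|r\|+\|\rho\|\le C\eta$. Now integrate Lemma 7 against the weight $\phi=C_\Omega-|z|^2\ge0$. By (18) and Lemma 9,
$$\|e\|^2\le C\eta^2+C\eta\|e\| .$$
Hence $\|\nabla(u_h-\tilde u_h)\|\le\|e\|\le C\eta$.

*A priori bounds.* From now on put
$$M_h=Dw_h+D^2g,\qquad r_h=R_\varepsilon(M_h,\sqrt f),\qquad\rho_h=\operatorname{rot}w_h,$$
and define $B_\phi$ using $r_h,\rho_h$. Constants may depend on $f$ and $g$. The choice $A=I/2$ shows that $\operatorname{div}w_h\ge r_h-\Delta g$. Lemma 7 with $M'=0$ and $\xi'=0$ gives, for $\phi\ge0$,
$$\int\phi\Big(\det Dw_h+\tfrac12r_h^2+\tfrac14\rho_h^2+\tfrac\varepsilon4|\operatorname{sym}M_h|^2\Big)\le B_\phi(w_h)+\int\phi\big(4f+r_h\Delta g-\det D^2g-\operatorname{cof}D^2g:Dw_h\big).$$
For $\phi=1$, (19) bounds the right side by $C(1+\|r_h\|+\|\rho_h\|)$. Therefore
$$\|r_h\|^2+\|\rho_h\|^2+\varepsilon\|\operatorname{sym}M_h\|^2\le C. \tag{20}$$

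Next let $0\le\phi\le C$ satisfy the hypothesis of Lemma 9 with $\Lambda\le C$. Apply (19) to $\phi w_h$, and use (18), (20) and Lemma 9. The result is
$$-\int w_h^\perp\cdot D^2\phi\,w_h^\perp\le C(1+\|w_h\|).$$
Take first $\phi=C_\Omega-|z|^2$. Then take the concave function $\phi=C_\Omega-(h^2+|z-z_0|^2)^{1/2}$ with $z_0\in\overline\Omega$, which has $-D^2\phi\ge ch^{-1}I$ on $B_h(z_0)$. We obtain
$$\|w_h\|\le C,\qquad\int_{\Omega\cap B_h(z_0)}|w_h|^2\le Ch. \tag{21}$$

*Existence.* For $\varepsilon>0$, integrating Lemma 7 shows that the continuous operator in (4) is strongly monotone on $W_h$. So (4) is solvable by the Browder–Minty theorem. For $\varepsilon=0$, fix the mesh and let $\varepsilon\downarrow0$. By (21) a subsequence of the solutions converges in the finite-dimensional space $W_h$. Its limit solves (4) by dominated convergence. Equation (5) then determines $u_h$. This proves (a).

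### 6.3. Convergence

Let $(\varepsilon,h)\to(0,0)$. Since (1) has at most one solution, we may pass to subsequences freely. In particular we assume $\sigma\to\sigma_0$.

Define $v_h\in g+(H^2\cap H^1_0)$ by $\Delta(v_h-g)=\operatorname{div}w_h$, and put $s_h=w_h-\nabla(v_h-g)\in W$. By (21) we may assume $v_h\rightharpoonup v$ in $H^1(\Omega)$.

**Step 1: approximate convexity.** We have $\operatorname{div}s_h=0$ and $\operatorname{rot}s_h=\rho_h$. By (20) and Lemma 8 we may assume $s_h\rightharpoonup s$ in $W$ and $r_h\rightharpoonup r$ in $L^2$. Testing (4) with interpolants of smooth fields and using density gives
$$\int r\operatorname{div}\psi+\sigma_0\operatorname{rot}s\operatorname{rot}\psi=0\qquad(\psi\in W).$$
The choice $\psi=s$ gives $s=0$. The choice $\psi=\nabla\Delta^{-1}r$ gives $r=0$.

For a unit vector $a$, use $A=(1-2\varepsilon)a\otimes a+\varepsilon I$ in the definition of $r_h$. With $c_\varepsilon=\varepsilon^2+(1-\varepsilon)^2$, this gives $a\cdot M_ha\ge c_\varepsilon r_h-\sqrt2\,\varepsilon|\operatorname{sym}M_h|$. Since $D^2v_h=M_h-Ds_h$, we have
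$$D^2v_h\ge S_h:=\big(c_\varepsilon r_h-\sqrt2\,\varepsilon|\operatorname{sym}M_h|\big)I-\operatorname{sym}Ds_h. \tag{22}$$
By (20) and the previous paragraph, $S_h\rightharpoonup0$ in $L^2$. Thus $v$ is convex.

The lower semicontinuous extension of $v$ to $\overline\Omega$ is given by limits along segments from the interior [20, Thm. 7.5]. So it equals the trace $g$ almost everywhere on each side. Being convex and lower semicontinuous on the closed side, it equals $g$ everywhere there. A finite lower semicontinuous convex function on a closed polygon is continuous [20, Thm. 10.2]. Hence $v\in C(\overline\Omega)$ and $v=g$ on $\partial\Omega$.

**Step 2: $v_h\to v$ uniformly.** It suffices to show that $v_h(z_h)\to v(z)$ whenever $z_h\to z$ in $\overline\Omega$.

For the upper bound, let $\theta_h\in H^2\cap H^1_0$ solve $\Delta\theta_h=\operatorname{tr}S_h$. Then $\theta_h\rightharpoonup0$ in $H^2$, so $\theta_h\to0$ uniformly. The function $v_h-\theta_h$ is subharmonic. If $z\in\partial\Omega$, bound it by the harmonic extension of $g$. If $z\in\Omega$, bound it by its means over small fixed balls. In both cases $\limsup v_h(z_h)\le v(z)$.

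For the lower bound, let $\omega\in C_c^\infty(\Omega)$ be a probability density. Averaging Taylor's formula gives
$$v_h(z)=\int\omega(p)\big[v_h(p)+\nabla v_h(p)\cdot(z-p)\big]\,dp+\int_\Omega\mathcal K(z,p):D^2v_h(p)\,dp,$$
where
$$\mathcal K(z,p)=(p-z)\otimes(p-z)\int_0^1t^{-3}\,\omega\Big(z+\frac{p-z}t\Big)\,dt .$$
The integrand vanishes for $t<|p-z|/\operatorname{diam}\Omega$. So $\mathcal K$ is bounded and positive semidefinite, and $\mathcal K(z_h,\cdot)\to\mathcal K(z,\cdot)$ in $L^2$. Apply the formula at $z_h$ and use (22):
$$\liminf v_h(z_h)\ge\int\omega(p)\big[v(p)+\nabla v(p)\cdot(z-p)\big]\,dp .$$
For $p\in\frac12(z+\Omega)$, convexity bounds the bracket below by $2v(p)-v(2p-z)$. Let the support of $\omega$ shrink to $z$ within this set. By continuity of $v$, we get $\liminf v_h(z_h)\ge v(z)$.

**Step 3: convergence of gradients.** By (22), $|\Delta v_h|\le\Delta v_h+2|\operatorname{tr}S_h|$. So $\Delta v_h$ is bounded in $L^1_{\rm loc}$. Also $\Delta v$ is a locally finite measure. For $0\le\zeta\in C_c^\infty(\Omega)$, Step 2 gives
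$$\int\zeta|\nabla(v_h-v)|^2=-\big\langle\Delta(v_h-v),\zeta(v_h-v)\big\rangle+\frac12\int(v_h-v)^2\Delta\zeta\to0 .$$
By Rellich's theorem $s_h\to0$ in $L^2$. Hence $w_h+\nabla g\to\nabla v$ in $L^2_{\rm loc}$.

**Step 4: the equation.** Fix $0\le\phi\in C_c^\infty(\Omega)$ and a neighbourhood $K\Subset\Omega$ of its support. For $\psi\in C_c^\infty(\Omega;\mathbb R^2)$ we have $B_\phi(I_h\psi)\to0$, because $r_h,\rho_h\rightharpoonup0$. Lemma 9 applied to $w_h-I_h\psi$ gives
$$\limsup|B_\phi(w_h)|\le C_\phi\|\nabla(v-g)-\psi\|_{L^2(K)} .$$
Since $\psi$ is arbitrary, $B_\phi(w_h)\to0$.

Let $Q>0$. For small $\varepsilon$ we have $R_\varepsilon(Q,\sqrt{\det Q})=0$, the minimum being attained at $A=\operatorname{cof}Q/\operatorname{tr}Q$. Lemma 7 gives
$$\int\phi\det(M_h-Q)\le B_\phi(w_h)+\int\phi\,r_h(\Delta g-\operatorname{tr}Q)+4\int\phi\big(\sqrt f-\sqrt{\det Q}\big)^2 .$$
The first two terms on the right tend to $0$. Apply (18) to the field $w_h+\nabla g-Qz$. By Step 3 and $\rho_h\rightharpoonup0$, the left side tends to $\langle\operatorname{Det}(v-q),\phi\rangle$. Lemma 5 shows that $v$ is the Alexandrov solution $u$.

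**Step 5: the function $u_h$.** By (5), $u_h-g$ is the Ritz projection of $v_h-g$ onto $X_h$. So $u_h-v_h$ is bounded in $H^1_0$ and orthogonal to $X_h$. It therefore tends weakly to $0$, and $u_h\rightharpoonup u$ in $H^1(\Omega)$.

Finally let the meshes be quasi-uniform. By (21) and an inverse estimate, $\|w_h\|_{L^\infty}\le Ch^{-1/2}$, and hence $\|w_h\|_{L^4}\le Ch^{-1/4}$. Since $s_h$ is bounded in $H^1\subset L^4$, also $\|\nabla(v_h-g)\|_{L^4}\le Ch^{-1/4}$.

By a theorem of Schatz [21], on quasi-uniform triangulations of a polygon the $L^\infty$ error of the Ritz projection is at most $C|\log h|$ times the best $L^\infty$ approximation error. Therefore
$$\|u_h-v_h\|_{L^\infty}\le C|\log h|\,\|(1-I_h)(v_h-g)\|_{L^\infty}\le C|\log h|\,h^{1/2}\|\nabla(v_h-g)\|_{L^4}\le Ch^{1/4}|\log h| .$$
Together with Step 2, this proves that $u_h\to u$ uniformly. ∎
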